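\documentclass[11pt]{amsart}
\usepackage[margin=30mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\UU}{\mathcal U}
\newcommand{\MM}{\mathcal M}
\newcommand{\Se}{\Sigma_{\mathrm{exc}}}
\newcommand{\dimH}{\dim_{\mathrm H}}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\osc}{\operatorname*{osc}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

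\title[The singular set in planar optimal transport]{Structure of the singular set in planar optimal transport}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35J96, 49Q22, 35R35}
\keywords{Optimal transport, Monge-Amp\`ere equation, singular set, free boundary}

\begin{document}

\begin{abstract}
We consider optimal transport with smooth positive densities onto a smooth planar domain of arbitrary shape. We show that, outside a closed set of Hausdorff dimension zero, the singular set is a smooth curve and the optimal map is smooth up to this curve from both sides. The exceptional set can be uncountable. For data of revolution in $\R^n$, the singular set is a smooth hypersurface outside a closed set of dimension at most $n-2$.
\end{abstract}
\maketitle

\section{Introduction}\label{introduction}

Let $f,g$ be probability densities on $\R^n$, $n\ge2$. We assume that $g$ vanishes outside a bounded open set $\Omega^*$ with Lipschitz boundary, and that
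\begin{equation}\label{densities}
0<f\in C^\infty(\Omega)\quad\text{and}\quad 0<g\in C^\infty(\overline{\Omega^*})
\end{equation}
for an open set $\Omega$. Nothing is required of $\partial\Omega$, or of $f$ outside $\Omega$. The optimal map for the quadratic cost is the gradient of a Lipschitz convex function $u$ on $\R^n$ satisfying $(Du)_\#(f\,dx)=g\,dy$, see \cite{B91,Mc95}. The \emph{singular set} $\Sigma$ consists of the points of $\Omega$ having no neighborhood in which $u$ is smooth with $D^2u>0$.

Caffarelli~\cite{C92} showed that $\Sigma$ is empty for convex targets, and that $Du$ can jump otherwise. Figalli~\cite{F10} in the plane, and Figalli and Kim~\cite{FK10} in general, proved that $|\Sigma|=0$. Answering a question from \cite{DPF14}, Chen, Li, Li, Liu and Wu~\cite{CLLLW} recently obtained the sharp bound $\dimH\Sigma\le n-1$ for smooth targets.

Behind these estimates lies a structural question. Is $\Sigma$ a smooth hypersurface outside a closed set of codimension two? In the plane, Yu~\cite{Y07} and Figalli~\cite{F10} described the nondifferentiability set of $u$ in terms of $C^1$ curves. Smoothness has been obtained when the target is built from convex or flat pieces. Kitagawa and McCann~\cite{KM19} and Chen and Liu~\cite{CL} treated separated convex components, and Chen, Li and Liu~\cite{CLL} proved that for a polygonal target $\Sigma$ is a smooth curve away from finitely many points. For polygons, McCann and Rakshit~\cite{MR} also bounded the length of $\Sigma$. Rakshit and Sen~\cite{RS} constructed examples with a prescribed analytic singular arc. A curved concave boundary raises a further difficulty: each of its points may generate a branch of $\Sigma$, and the branches may accumulate.

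We call $x\in\Sigma$ an \emph{interface point} if, near $x$, the set $\Sigma$ is a $C^\infty$ hypersurface across which $Du$ jumps, and on each side $u$ is $C^\infty$ with $D^2u>0$ up to $\Sigma$. The remaining points of $\Sigma$ form the \emph{exceptional set} $\Se$, which is relatively closed in $\Omega$. Our main result answers the structural question in the plane.

\begin{theorem}\label{main}
Let $n=2$ and assume \eqref{densities}. If $\partial\Omega^*$ is of class $C^\infty$, except possibly at finitely many points, then
\[
\dimH\Se=0.
\]
\end{theorem}

The conclusion cannot be improved to finiteness or countability. In Example~\ref{cantor}, the target is smooth, the densities are constant, and $\Se$ contains a Cantor set.

The set $\Se$ contains the set $E$ of differentiability points mapped to $\partial\Omega^*$. For $n=2$, the key estimate $\dimH E\le1$ of \cite{CLLLW} thus improves to $\dimH E=0$, provided that $g$ is smooth up to the boundary. The size of this set is also asked about in \cite{MR}. The theorem has the following consequence, which covers rotationally symmetric dumbbells.

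\begin{corollary}\label{revolution}
Let $n\ge3$, assume \eqref{densities}, and let $\partial\Omega^*$ be of class $C^\infty$. If $\Omega,\Omega^*,f,g$ are invariant under the orthogonal maps fixing the $x_n$-axis pointwise, then $\dimH\Se\le n-2$.
\end{corollary}

We do not prove this bound for general targets when $n\ge3$. Our argument uses planar topology in an essential way.

Let $n=2$. The Legendre transform $v=u^*$ is $C^1$ on the open set $O=\partial u(\Omega)$, and $\Sigma=Dv(O\cap\partial\Omega^*)$. A \emph{cap} is a closed arc $I\subset O\cap\partial\Omega^*$ whose two endpoints have the same image under $Dv$. Its image is a branch of $\Sigma$, and its \emph{size} is $\diam Dv(I)$. The central step is to show that there are very few branches of any given size.

\begin{proposition}\label{capcount}
Under the hypotheses of Theorem~\ref{main}, let $y_0\in O$ be a smooth point of $\partial\Omega^*$ at which the curvature is nonzero and $\Omega^*$ is concave. Suppose that $\partial u(Dv(y_0))$ has empty interior. Then $y_0$ lies in an open boundary arc which, for all $\eta>0$ and $0<\epsilon<1$, contains at most $C_\eta\epsilon^{-\eta}$ disjoint caps of size at least $\epsilon$.
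\end{proposition}

We explain the idea for equal constant densities and the target $\{G>0\}$, where $G=y_2+y_1^2/2$. The solution
\[
\frac{x_1^2}{2x_2}+\frac{x_2^3}6\qquad(x_2>0),
\]
which also appears in \cite{MR}, collapses the whole parabola to one point. The gradient graphs of its translates fill the level sets of
\[
\theta=x_2-\sqrt{2G}.
\]
On the gradient graph of $u$, the function $\theta$ has no local extremum unless it is locally constant, and this remains true on the free boundary $\{G=0\}$. Each oscillation of $x_2$ along the free boundary must therefore continue into the interior. There the graph is smooth, and oscillations can be counted by polynomial approximation. For general data we construct $\theta$ to arbitrarily high order. At all points outside a set of dimension zero, the branches are then negligible. We expand $Dv$ along $\partial\Omega^*$ at these points. A nonzero linear term excludes nearby branches and gives an interface point, while a vanishing linear term is handled as in Sard's theorem.

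Several ingredients come from elsewhere. We parametrize the graph by Moreau's regularization~\cite{M65}, as is done in \cite[Section~6]{CLLLW}. The level sets of $\theta$ are Levi-flat barriers, in the pseudoholomorphic interpretation of the equation that goes back to Gromov~\cite{G85}; see also \cite{Sm}. The counting combines a classical nodal line argument with the method of Yomdin~\cite{Yo83}. The expansion is a boundary version of that of Hartman and Wintner~\cite{HW53}.

Section~\ref{preliminaries} fixes the notation, and Section~\ref{localization} studies the subdifferentials near the target boundary. Proposition~\ref{capcount} is proved in Section~\ref{counting}. Section~\ref{expansions} gives the expansion, and Section~\ref{planar} proves Theorem~\ref{main}. Section~\ref{higher} deduces the corollary.

\section{Preliminaries}\label{preliminaries}

Let $w$ be convex on a bounded open convex set $S\subset\R^n$, with $\det D^2w\ge c_0>0$ in the Alexandrov sense. Then
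\begin{equation}\label{volume}
|S|\le C(n,c_0)\bigl(\osc_S w\bigr)^{n/2},
\end{equation}
and $w$ is strictly convex if $n=2$, see \cite[Lemmas~2.2 and~2.3]{Mo15}. Until Section~\ref{higher} we assume the hypotheses of Theorem~\ref{main}. All arguments are local in $\Omega$, and constants may depend on the compact subset under consideration. The next lemma is essentially contained in \cite{F10,FK10}.

\begin{lemma}\label{basic}
The set $O=\partial u(\Omega)$ is open, $v=u^*\in C^1(O)$, and
\begin{equation}\label{mass}
\int_{Dv(B)}f=\int_{B\cap\Omega^*}g\qquad\text{for Borel sets }B\subset O.
\end{equation}
In $O\cap\Omega^*$, $v$ is smooth and $D^2v>0$. Moreover $\Sigma=Dv(O\cap\partial\Omega^*)$. For $x\in\Sigma$, the set $\partial u(x)$ misses $\Omega^*$ and has all its extreme points on $\partial\Omega^*$.
\end{lemma}

\begin{proof}
Since $\det D^2u\ge f/\sup g$, the function $u$ is strictly convex in $\Omega$. So for $y$ near a point of $O$, the function $u(x)-x\cdot y$ has a unique minimum point, which lies in $\Omega$. This gives the first two claims, and \eqref{mass} follows by duality. Hence $v$ is a strictly convex Alexandrov solution of $\det D^2v=g/f(Dv)$ in $O\cap\Omega^*$. It is smooth there by Caffarelli's interior theory~\cite[Chapter~4]{F17}.

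If $\partial u(x)$ meets $\Omega^*$, it follows that it is one point and that $x\notin\Sigma$. Conversely, near a point $x\notin\Sigma$ the map $Du$ is open with values in $\overline{\Omega^*}$, so $Du(x)\in\Omega^*$. Finally, extreme points of $\partial u(x)$ are limits of gradients and therefore lie in $\overline{\Omega^*}$.
\end{proof}

For $x\in\Omega$ we call $\partial u(x)$ the \emph{face} of $x$. Distinct points have disjoint faces, faces depend upper semicontinuously on $x$, and $v$ is affine on each face. We often use the monotonicity inequality $(x-x')\cdot(y-y')\ge0$ for $y\in\partial u(x)$, $y'\in\partial u(x')$.

The problem is preserved by translations and by the changes $x\mapsto Bx$, $y\mapsto\lambda B^{-\mathsf T}y$ with $\lambda>0$. Let $y_0\in O$ be a smooth point of $\partial\Omega^*$. Coordinates are \emph{adapted} at $y_0$ if $y_0=Dv(y_0)=0$, $f(0)=g(0)$, and near the origin
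\[
\Omega^*=\{F>0\},\qquad F(y)=y_2-\varrho(y_1),\qquad\varrho(0)=\varrho'(0)=0.
\]
Any direction transversal to $\partial\Omega^*$ can be taken as the vertical one. We write
\[
\kappa=-\varrho'',\qquad\beta(s)=(s,\varrho(s)),\qquad\xi(s)=(\xi_1(s),\xi_2(s))=Dv(\beta(s)).
\]
To \emph{recenter} at $\beta(s_1)$, we translate, apply the shear $y_2\mapsto y_2-\varrho'(s_1)y_1$, and dilate $y$. This changes $F$ and $x_2-\xi_2(s_1)$ only by constant factors, and the change tends to the identity as $s_1\to0$.

Let $\Phi(z)=\min_y\{v(y)+\frac12|z-y|^2\}$. By \cite{M65}, $\Phi\in C^{1,1}$, $0\le D^2\Phi\le I$, and
\[
x(z)=D\Phi(z),\qquad y(z)=z-D\Phi(z)
\]
is the unique pair with $x+y=z$ and $y\in\partial u(x)$. The map $y\mapsto y+Dv(y)$ is a homeomorphism of $O$ onto an open set, and we use it to pass between the variables $y$ and $z$. Let $\UU$ be the image of $O\cap\Omega^*$. Near the origin, $\partial\UU$ is the curve $\omega(s)=\beta(s)+\xi(s)$. By monotonicity, $y(z)$ lies in the closed disc with diameter $[0,z]$. Hence
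\begin{equation}\label{sides}
re_2\in\UU\quad\text{and}\quad-re_2\notin\UU\qquad\text{for small }r>0.
\end{equation}

In $\UU$ we have $f\det D^2\Phi=g\det(I-D^2\Phi)$, that is,
\begin{equation}\label{minty}
\Delta\Phi=1+q(z,D\Phi)\det D^2\Phi,\qquad q(z,p)=1-\frac{f(p)}{g(z-p)}.
\end{equation}
Here $g$ is extended smoothly, and $q(0,0)=0$. The operator $\mathcal A=a^{ij}\partial_{ij}$ with $a=I-q\cof D^2\Phi$ is uniformly elliptic, and differentiation of \eqref{minty} gives
\begin{equation}\label{linearized}
|\mathcal Ax_k|\le C\det D^2\Phi\le C.
\end{equation}
The planar $C^{1,\alpha}$ estimate \cite[Theorem~12.4]{GT} and Schauder theory now yield
\begin{equation}\label{interior}
|D^kx(z)|\le C_k\dist(z,\partial\UU)^{1-k}\qquad(z\in\UU\text{ near }0,\ k\ge1).
\end{equation}

Since $v_{22}>0$, the variables $(s,t)=(y_1,x_2)$ are also coordinates on $\UU$ near the origin. Put $X=x_1$ and $G=\max\{F(y),0\}$. Let $m=g(y)/f(x)$, a smooth positive function of $(s,t,X,G)$. Conservation of mass and the symmetry of $D^2v$ read
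\begin{equation}\label{system}
X_s=mG_t,\qquad X_t=-G_s-\varrho'(s).
\end{equation}
With $\LL=\partial_{ss}+m\partial_{tt}$ and total derivatives $D_s,D_t$, we obtain
\begin{equation}\label{second}
\LL G=\kappa(s)-(D_tm)G_t,\qquad\LL X=(D_sm)G_t.
\end{equation}

\section{Localization and faces}\label{localization}

\subsection{A H\"older estimate}
Caffarelli's localization argument~\cite{C92} relies on a doubling property which may fail here. We replace it by the choice of an extremal section.

\begin{lemma}\label{holder}
On each compact subset of $O$, the map $Dv$ is H\"older continuous with some exponent $\gamma>0$.
\end{lemma}

\begin{proof}
A section of height $h$ is a set $S=\{u<\ell+h\}$, where $\ell$ is a supporting affine function. Fix a compact set $Q\subset\Omega$. By strict convexity there are $h_0>0$ and $\Omega'\Subset\Omega$ such that all sections of height at most $h_0$ meeting $Q$ lie in $\Omega'$. We claim that, for a large $A$, the quantity
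\[
\mathcal F(S)=(\diam S)^A|S|h^{-3}
\]
is bounded on these sections. Since $u$ is Lipschitz, $|S|\ge ch^2$, so the claim gives $(\diam S)^A\le Ch$. Thus $|x-x'|^A\le C(y-y')\cdot(x-x')$ for $x,x'\in Q$ with subgradients $y,y'$, which proves the lemma.

We choose in order $L\gg1$, $M\gg L$, $\delta\ll1/L$, and finally $A\ge6$ and $A'$ large. Fix $x\in Q$ and $h_1\in(0,h_0)$. Among sections containing $x$ with height in $[h_1,h_0]$, take $S$ for which $\mathcal F(S)$ is at least half the supremum. Let $d=\diam S$. If $h\ge h_0/M$ or $d^2\le A'h$, then $\mathcal F(S)$ is bounded independently of $x,h_1$. We assume that neither holds and derive a contradiction.

Let $[a,b]$ be a diameter of $\overline S$, with unit direction $e$. Take an ellipse with $\mathcal E\subset\overline S\subset2\mathcal E$, the dilation being about its center. Let $\ell_p$ support $u$ at a point of $\frac12\mathcal E$ with slope $p$. The function $\ell_p-\ell$ is nonnegative at that point and at most $h$ on $\mathcal E$, so its oscillation on $S$ is at most $8h$. Therefore
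\begin{equation}\label{engulf}
|(p-D\ell)\cdot e|\le8h/d\quad\text{and}\quad S\subset S_p(\lambda):=\{u<\ell_p+\lambda h\}\quad(\lambda\ge9).
\end{equation}
The choice of $S$ gives $|S_p(10)|\le2000|S|$, hence $S_p(10)\subset C\mathcal E$. It also gives $\diam S_p(M)\le(2M^3)^{1/A}d\le(1+\delta)d$. By \eqref{volume}, $S_p(M)$ lies within $CMh/d\le\delta d$ of the line through $a,b$. So it lies within $2\delta d$ of $[a,b]$.

The admissible slopes $p$ have $g$-mass at least $c|S|$. Since $\partial\Omega^*$ is Lipschitz, we can find a set $P$ of them and a unit vector $\nu$ with
\[
|P|\ge c|S|,\qquad|\nu\cdot e|\ge c,\qquad P+[0,c]\nu\subset\Omega^*.
\]
Put $\sigma=17h/(d|\nu\cdot e|)$. The sets $P+k\sigma\nu$, $1\le k\le L$, are disjoint by \eqref{engulf}, and lie in $\Omega^*$ because $A'$ is large. Let $p\in P$. Since $2L\sigma d<Mh$, the function $u-\ell_p-k\sigma\nu\cdot x$ attains its minimum at some $x'\in S_p(M)$. Comparison with the better of the two points $a,b$ shows that
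\[
(u-\ell_p)(x')\le9h+2\delta dL\sigma<10h.
\]
Thus $Dv$ maps all $L$ translates into $C\mathcal E\cap\Omega'$. By \eqref{mass}, $cL|S|\le C|S|$ with $c,C$ independent of $L$. This is false for large $L$.
\end{proof}

In adapted coordinates, suppose that a face contains a segment near the origin which lies over an interval of length $j$, at vertical distance at most $h$ from the graph of $\varrho$. The parallelogram between heights $h$ and $2h$ above this segment lies in $\Omega^*$. On it, $v$ differs from an affine function by at most $Ch^{1+\gamma}$. By \eqref{volume},
\begin{equation}\label{hug}
j\le Ch^\gamma.
\end{equation}

\subsection{Approximate Cauchy--Riemann equations}
We now regard $x_1$ and $G$ as Lipschitz functions of $z=z_1+iz_2$ in a full neighborhood of the origin. If $y(z)\notin\overline{\Omega^*}$, then $y(z)$ lies in an open segment contained in a face. Let $k(z)$ be the least absolute slope of such a segment. Set $k(z)=0$ if $y(z)\in\overline{\Omega^*}$.

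\begin{lemma}\label{cr}
Almost everywhere near the origin, $|\bar\partial(x_1+iG)|\le C(|z|+k(z))$.
\end{lemma}

\begin{proof}
In $\UU$ we have $\Delta\Phi=1+O(|z|)$ and $\nabla G=\nabla y_2+O(|z|)$. The same holds almost everywhere on $\{F(y)=0\}$. Indeed, there $\nabla G=\nabla(F(y))=0$, and $\det Dx=\det Dy=0$ by the area formula and \eqref{mass}. Since $2\bar\partial(x_1+iy_2)=\Delta\Phi-1$, the claim follows on $\{F(y)\ge0\}$. On $\{F(y)<0\}$ we have $G=0$, and $x(z)$ is constant along a segment of slope $\pm k(z)$. The symmetry of $Dx$ gives $|\nabla x_1|\le k(z)$.
\end{proof}

A Lipschitz function with $|\bar\partial W|\le\epsilon$ in an open subset of $B_r$ differs from a holomorphic function by at most $C\epsilon r$, as one sees by subtracting the Cauchy transform of $\bar\partial W$. By the Borel--Carath\'eodory inequality,
\begin{equation}\label{harnack}
|\bar\partial W|\le\epsilon\text{ and }\Im W\ge0\text{ in }B_r,\quad W(0)=0\quad\Longrightarrow\quad|W|\le C\epsilon r\text{ in }B_{r/2}.
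\end{equation}

\subsection{Tangent faces}
A \emph{transversal chord} is a segment which meets $\overline{\Omega^*}$ only at its two endpoints and is transversal to $\partial\Omega^*$ at both. A smooth boundary point is \emph{flat} if the curvature vanishes there to infinite order.

\begin{lemma}\label{faces}
There is a countable set $\mathcal C$ such that the face of each $x\in\Sigma\setminus\mathcal C$ is a point or a transversal chord, and meets $\partial\Omega^*$ only at smooth points which are flat or have nonzero curvature.
\end{lemma}

\begin{proof}
Only countably many faces have interior points, or contain a nonsmooth boundary point, or contain a finite-order zero of the curvature. We discard them. It remains to count the faces which contain a tangent segment issuing from a boundary point. At a concave point such a segment would enter $\Omega^*$. At a flat point its short initial pieces would violate \eqref{hug}. So the point is strictly convex.

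Suppose there are uncountably many such points. Then uncountably many of the segments have the same orientation and length at least some $l>0$, and one of their initial points is a two-sided limit of the others. We adapt coordinates there, with the segments pointing to the right. Thus $\kappa(0)<0$, and there are tangent segments $I_j$ issuing from $\beta(s_j)$, where $s_j\uparrow0$. Fix a small $l'>0$ such that all $I_j$ reach the line $\{y_1=l'\}$.

\emph{Step 1. Nearby faces.} Let $y$ lie strictly between $I_j$ and the graph, with $s_j<y_1<l'$. Its face misses $I_j$. If $y$ is not interior to that face, it is interior to an edge. To the left this edge meets the graph at some $\beta(s')$ with $s_j<s'<y_1$. To the right it cannot meet the strictly convex graph again, so it reaches $\{y_1=l'\}$ above $I_j$. Its slope is therefore $O(|s_j|)$ when $|y|\le|s_j|$.

Every face meeting this region has such an edge, obtained by moving down to the boundary of the face. If $y_1<0$, the edge passes through or below the origin, so $v_2(y)\le v_2(0)=0$. Hence $\xi_2(s)\le0$ for small $s\le0$.

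\emph{Step 2. Lower bound.} By Step 1, for small $r_0$ the quarter disc $\{s<0<t,\ s^2+t^2<r_0^2\}$ lies in the range of the coordinates $(s,t)$ on $\UU$. In it,
\begin{equation}\label{logbound}
G\ge\Gamma:=c|s|t\log\frac{r_0}{\sqrt{s^2+t^2}}
\end{equation}
for a small $c>0$. Indeed, $\Gamma$ vanishes on the boundary and $|\LL\Gamma|\le Cc$. At an interior minimum of $G-\Gamma$ we would have $|\nabla G|\le Cc$, so \eqref{second} would give $\LL(G-\Gamma)\le\kappa+Cc<0$.

\emph{Step 3. Upper bound.} Let $r=|s_j|/2$. For $z\in B_r$, put $W=x_1+iG$ if $y(z)$ is on or above $I_j$, and $W=\xi_1(s_j)$ otherwise. This function is Lipschitz, and $|\bar\partial W|\le Cr$ by Step 1 and Lemma~\ref{cr}. So $|W|\le Cr^2$ in $B_{r/2}$ by \eqref{harnack}. At $z=(-r/4,r/4)$ we get $y_2\le Cr^2$, hence $r/5\le t\le r$. Since $v_2\le0$ below $I_j$, the point $y$ is above $I_j$, and $s=-r/4+O(r^2)$. As $t>\xi_2(s)$, we have $z\in\UU$. Now $G\le Cr^2$ contradicts \eqref{logbound} for large $j$.
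\end{proof}

\section{Counting branches}\label{counting}

In adapted coordinates we identify a cap with its parameter interval $[a,b]$. The segment $[\beta(a),\beta(b)]$ lies in a face, hence on or below the graph. Let $y$ be in the closed region between this segment and the graph, and let $x=Dv(y)$. Monotonicity with respect to $\beta(a)$, $\beta(b)$ and the point of the segment below $y$ gives
\begin{equation}\label{capcone}
x_2\ge\xi_2(a)\quad\text{and}\quad|x_1-\xi_1(a)|\le\max_{[a,b]}|\varrho'|\,\bigl(x_2-\xi_2(a)\bigr).
\end{equation}
Thus $\xi_2$ rises and falls by at least $c\epsilon$ along a cap of size $\epsilon$.

Let $y_0$ be as in Proposition~\ref{capcount}. We adapt coordinates at $y_0$ so that the face of $0$ meets $\{y_1=0\}$ only at the origin. Then $\kappa>0$ on some interval $[-s_0,s_0]$. For small $s_0$, no $\xi(s)$ with $|s|\le s_0$ has a nontrivial vertical segment as its face. Indeed, by upper semicontinuity both endpoints would be near the origin, hence on the graph.

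\subsection{A maximum principle up to the boundary}
Let $\Gamma(s,t,X)$ be smooth, and consider $H=G-\Gamma(s,t,X)$ on $\UU$. At a point where $H=0$ and $\nabla H=0$, the system \eqref{system} gives
\[
G_s-m\Gamma_XG_t=\Gamma_s,\qquad\Gamma_XG_s+G_t=\Gamma_t-\Gamma_X\varrho'.
\]
The determinant is $1+m\Gamma_X^2>0$. So $\nabla G$ and $\nabla X$ are smooth functions of $(s,t,X,\Gamma,D\Gamma)$ at such a point. By \eqref{second}, there
\begin{equation}\label{levi}
\LL H=\mathcal Q[\Gamma]:=-m(s,t,X,\Gamma)\Gamma_{tt}+\mathcal R.
\end{equation}
Here $\mathcal R$ is a smooth function of $(s,t,X,\Gamma,D\Gamma)$ and of the second derivatives of $\Gamma$ other than $\Gamma_{tt}$. It equals $\kappa(s)$ when $\Gamma$ and these derivatives vanish.

Fix an integer $K\ge2$. Solving \eqref{levi} term by term, we find smooth coefficients such that
\[
\Gamma^a=\sum_{j=2}^{K+1}c_j(s,X,a)(t-a)^j\quad\text{satisfies}\quad\mathcal Q[\Gamma^a]=O(|t-a|^K),
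\]
with $c_2=\kappa/(2m)>0$. For small $G$, the equation $G=\Gamma^\theta(s,t,X)$ has a unique solution $\theta\le t$ close to $t$. Taking square roots and using the implicit function theorem, we see that
\begin{equation}\label{theta}
\theta=\Theta(s,t,X,\sqrt G),\qquad\Theta\text{ smooth},\qquad\Theta(s,t,X,0)=t.
\end{equation}

Constants may now depend on $K$. Let $\epsilon$ be small, $r=\epsilon^{2/K}$ and $0<\epsilon'\le\epsilon^2$. Set
\[
\Gamma_+^a=\Gamma^a+\epsilon(t-a)^2+\epsilon^2(t-a),\qquad\Gamma_-^a=\Gamma^a-\epsilon(t-a)^2+\epsilon'.
\]
For $0\le t-a\le r$ these functions are strictly decreasing in $a$, and $\mathcal Q[\Gamma^a_\pm]=\mp2m\epsilon+O(\epsilon r+\epsilon^2)$. Hence
\begin{equation}\label{signs}
\mathcal Q[\Gamma_+^a]<0<\mathcal Q[\Gamma_-^a].
\end{equation}
Let $N=\{z\in\overline\UU:|s|<s_0,\ G<c_0r^2\}$ in our chart, with $c_0$ small. The equations $G=\Gamma_\pm^{\theta_\pm}$ define continuous functions $\theta_+$ on $N$ and $\theta_-$ on $N\cap\{G\ge\epsilon'\}$, with values in $[t-r/2,t]$. Since $\Gamma^a$ vanishes exactly to second order at $a=t$,
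\begin{equation}\label{close}
|\theta_\pm-\theta|\le C\epsilon.
\end{equation}

\begin{lemma}\label{extrema}
The function $\theta_+$ has no local maximum on $N$, and $\theta_-$ has no local minimum on $N\cap\{G\ge\epsilon'\}$.
\end{lemma}

\begin{proof}
Suppose $\theta_-$ has a local minimum with value $a$. The point lies in $\UU$, and $G\le\Gamma_-^a$ at nearby points with $G\ge\epsilon'$. The same inequality holds where $G<\epsilon'$, because $\Gamma_-^a\ge\epsilon'$. So $G-\Gamma_-^a$ has an interior local maximum equal to zero, contrary to \eqref{levi} and \eqref{signs}. A local maximum of $\theta_+$ in $\UU$ is excluded in the same way.

Suppose $\theta_+$ has a local maximum at $\omega(s_1)$, with value $a=\xi_2(s_1)$. Since $G\ge\epsilon^2(t-\theta_+)$,
\begin{equation}\label{lineargrowth}
v_2\le a+\epsilon^{-2}F\qquad\text{in }\overline{\Omega^*}\text{ near }\beta(s_1).
\end{equation}
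Recenter at $\beta(s_1)$, so that $a=0$. We distinguish two cases.

If the face of $0$ is a point, the nearby faces are small, and their edges are short chords of the graph. So $k(z)\to0$ as $z\to0$. By Lemma~\ref{cr} and \eqref{harnack}, $G=o(|z|)$. At $z=\lambda e_2\in\UU$ we then have $y_2=o(\lambda)$ and $x_2=\lambda-o(\lambda)$. This contradicts \eqref{lineargrowth}.

Otherwise the face contains a nonvertical segment issuing from the origin. We may assume that $v\ge0$, with equality on the face. Then $v_2=0$ on the segment and $v_2\le0$ on the graph. By convexity, $v=0$ on a short arc of the graph above the segment. By \eqref{lineargrowth}, $0\le v\le CF^2$ above this arc. For small $j$, the set $\{0<F<Cj^2\}$ above the arc contains a parallelogram of area $j^3$. So \eqref{volume} gives $j^3\le Cj^4$, which is absurd.
\end{proof}

\subsection{The oscillation estimate}

\begin{proof}[Proof of Proposition~\ref{capcount}]
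\emph{Step 1. An interior arc.} Points at which a disc in $\UU$ touches $\partial\UU$ are dense in $\partial\UU$. Fix two of them, $\omega(s_-)$ and $\omega(s_+)$, with $-s_0/2<s_-<0<s_+<s_0/2$. Fix short disjoint segments $\sigma_\pm$ issuing from them along the radii of the discs. Let $J=(s_-,s_+)$. These choices do not depend on $K$ or $\epsilon$.

Follow $\sigma_\pm$ until $G$ first equals $c_0r^2/2$, and join the two points along this level curve. Replace the level curve by a path within distance $Cr^3$ running along a square grid of mesh $r^3$, and erase loops. Since $G$ is Lipschitz, we obtain a simple polygonal arc $\Pi\subset N$ from $\omega(s_-)$ to $\omega(s_+)$. It consists of initial pieces of $\sigma_\pm$ and of at most $Cr^{-6}$ segments of length at most $Cr^3$, at distance at least $cr^2$ from $\partial\UU$. Together with $\omega(J)$, it bounds a closed Jordan region $R$. In the coordinates $(y_1,F)$ the set $N$ is a rectangle. Hence $R\subset N$, and $R\setminus\Pi$ is open in $N$.

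\emph{Step 2. Oscillations on $\Pi$.} On the two end pieces of $\Pi$ of length $\epsilon^2$, the oscillation of $\theta$ is at most $C\epsilon$. Cut the rest into at most $Cr^{-6}$ segments, each of length at most $Cr$ times its distance to $\partial\UU$. By \eqref{interior}, on each segment the functions $s,t,X,G$ are within $Cr^K=C\epsilon^2$ of polynomials of degree less than $K$. We may take the polynomial for $G$ positive. The arguments of $\Theta$ vary by at most $C\sqrt r$, so $\Theta$ is within $C\epsilon$ of its Taylor polynomial of degree $K-1$. Thus $\theta$ is within $C\epsilon$ of a function $P_1+P_2\sqrt{P_3}$, where the $P_i$ are polynomials of bounded degree. Such a function has a bounded number of intervals of monotonicity.

Consequently there is $C_1$ with the following property. Any ordered sequence of points of $\Pi$ along which $\theta$ alternately rises and falls by at least $C_1\epsilon$ has at most $Cr^{-6}$ terms.

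\emph{Step 3. Paths to $\Pi$.} Let $C_2$ exceed the constant in \eqref{close} by two. We claim that, for $s\in J$, the components of
\[
R\cap\{\theta>\xi_2(s)-C_2\epsilon\}\quad\text{and}\quad R\cap\{\theta<\xi_2(s)+C_2\epsilon\}
\]
containing $\omega(s)$ both meet $\Pi$. Note that they are relatively open and path connected.

Suppose the first component $V$ misses $\Pi$. The maximum of $\theta_+$ on $\overline V$ is at least $\xi_2(s)$. By \eqref{close} it is attained in $V$, so it is a local maximum on $N$. This contradicts Lemma~\ref{extrema}. For the second component $V$, choose $\epsilon'$ so small that the point $y=\beta(s)+\epsilon'e_2$ belongs to $V$ and has $\theta_-=t\le\xi_2(s)+\epsilon$. Then minimize $\theta_-$ on $\overline V\cap\{G\ge\epsilon'\}$ and argue in the same way.

\emph{Step 4. Conclusion.} Let $s_1<\dots<s_p$ be points of $J$ along which $\xi_2$ alternately rises and falls by at least $(C_1+2C_2)\epsilon$. Join each $\omega(s_i)$ to a point $\pi_i\in\Pi$, using the first set of Step 3 at the high points and the second at the low points. Consecutive paths are disjoint. By the Jordan curve theorem, $\pi_1,\dots,\pi_p$ occur in this order on $\Pi$. Along them $\theta$ alternately rises and falls by at least $C_1\epsilon$. Step 2 gives
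\[
p\le Cr^{-6}=C\epsilon^{-12/K}.
\]
By \eqref{capcone}, disjoint caps of size at least $C\epsilon$ produce such a sequence, with one high point in each cap. Since $K$ is arbitrary, the proposition follows.
\end{proof}

\begin{lemma}\label{smallcaps}
There is a set $\mathcal N$ with $\dimH\mathcal N=0$ such that the face of each $x_0\in\Sigma\setminus(\mathcal C\cup\mathcal N)$ is a transversal chord. In coordinates adapted at either endpoint, all caps $I$ sufficiently near $0$ satisfy
\begin{equation}\label{tiny}
\diam\xi(I)\le C|\xi(s)|^2+C_K|s|^K\qquad(s\in I,\ K\ge1).
\end{equation}
\end{lemma}

\begin{proof}
Countably many arcs $J$ cover all points to which Proposition~\ref{capcount} applies. For each $J$ and $k$, choose a maximal disjoint family of caps in $J$ with size in $(2^{-k-1},2^{-k}]$. Center a disc of radius $3\cdot2^{-k/2}$ on the image of each. There are at most $C_\eta2^{k\eta}$ discs, so the points covered for infinitely many $k$ form a set of dimension zero. Let $\mathcal N$ be the union of these sets over $J$. If $x_0\notin\mathcal N$, maximality shows that every cap $I\subset J$ of small size satisfies
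\[
\diam Dv(I)\le\dist(x_0,Dv(I))^2.
\]

Let $x_0\in\Sigma\setminus(\mathcal C\cup\mathcal N)$, and adapt coordinates at a point of $\partial\Omega^*$ in its face. If $\kappa(0)>0$, we have just proved \eqref{tiny}. If $\kappa(0)<0$, there are no caps near $0$. At a flat point, let $I=[a,b]$ and $d=\max(|a|,|b|)$. By \eqref{hug}, $b-a\le C_Kd^K$ for all $K$. In particular $d\le2|s|$ on $I$, and Lemma~\ref{holder} gives \eqref{tiny}.

Suppose the face of $x_0$ is a point. For small $\lambda>0$, the face containing $-\lambda e_2$ is small and does not contain $0$. It therefore has extreme points $\beta(a),\beta(b)$ with $a<0<b$. The cap $[a,b]$ has positive size, which contradicts \eqref{tiny} with $s=0$.
\end{proof}

\section{Expansions at a transversal chord}\label{expansions}

\subsection{The main curve}
Let the face of $x_0$ be a transversal chord $[y_+,y_-]$. We use \emph{chord coordinates} at $y_+$, that is, adapted coordinates in which $y_-=-Le_2$ with $L>0$. Everything below applies equally at $y_-$.

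For $x$ near $x_0$, the set $\partial u(x)\cap\overline{\Omega^*}$ is close to $\{y_+,y_-\}$. Let $U_\pm$ be the relatively closed set of those $x$ for which it has a point near $y_\pm$. The \emph{main curve} is $\Sigma_0=U_+\cap U_-$. Let $x,x'\in\Sigma_0$, and let $p_\pm,p'_\pm$ be such points of their faces. Monotonicity for the pairs $p'_+,p_-$ and $p'_-,p_+$ gives
\begin{equation}\label{normal}
|(x'-x)\cdot(p_+-p_-)|\le|x'-x|\max_\pm|p'_\pm-p_\pm|.
\end{equation}
Monotonicity also shows that $\pm\lambda e_2\notin U_\mp$ for small $\lambda>0$. So each vertical line near $0$ meets $\Sigma_0$, by connectedness. Thus $\Sigma_0$ is a Lipschitz graph over the $x_1$-axis, with arbitrarily small constant near $0$.

Let $\MM$ be the closed set of small $s$ with $\xi(s)\in\Sigma_0$. Each point of $\Sigma_0$ near $0$ is $\xi(s)$ for some small $s\in\MM$, and $\xi_1$ is nondecreasing on $\MM$ by monotonicity. It follows that $\MM$ accumulates at $0$ from both sides, and that $\xi(a)=\xi(b)$ for each complementary interval $(a,b)$. In other words, the gaps of $\MM$ are caps.

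\begin{lemma}\label{flatness}
For $0<\alpha<1$ there is a set $\mathcal N_\alpha$ with $\HH^\alpha(\mathcal N_\alpha)=0$ such that, for $x_0\in\Sigma\setminus(\mathcal C\cup\mathcal N\cup\mathcal N_\alpha)$ and in chord coordinates at either endpoint,
\begin{equation}\label{flat}
|\xi_2(s)|\le C|\xi(s)|^{1+\alpha}+C_K|s|^K\qquad(s\text{ small},\ K\ge1).
\end{equation}
\end{lemma}

\begin{proof}
Along a main curve, the points $p_\pm$ move monotonically on $\partial\Omega^*$. Their increments are thus controlled by a finite measure on the $x_1$-axis. Its upper $\alpha$-density is finite outside an $\HH^\alpha$-null set. At the remaining points, the right side of \eqref{normal} is at most $C_x|x'-x|^{1+\alpha}$.

For each $j$, the set of points whose face is a transversal chord of length at least $1/j$ lies, near each of its points, in the main curve of that point. So countably many main curves suffice, and we let $\mathcal N_\alpha$ be the union of their null sets. This proves \eqref{flat} for $s\in\MM$. For $s$ in a gap, compare $\xi(s)$ with its value at an endpoint and use \eqref{tiny}.
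\end{proof}

\subsection{The expansion}
We need an approximate reflection principle. Write $\zeta=\zeta_1+i\zeta_2$.

\begin{lemma}\label{reflection}
Let $\nu>1$ and let $w$ be a complex Lipschitz function on a closed upper half disc centered at $0$. Suppose
\[
|\Im w|\le C|\zeta|^\nu\ \text{ on }\{\zeta_2=0\}\quad\text{and}\quad|\bar\partial w|\le C\min\{1,|\zeta|^\nu/\zeta_2\}.
\]
For each noninteger $\mu'\in(1,\nu)$ there is a polynomial $P$ with real coefficients and degree less than $\mu'$ such that $w=P(\zeta)+O(|\zeta|^{\mu'})$.
\end{lemma}

\begin{proof}
Subtract $i(1-\zeta_2/|\zeta_1|^\nu)_+\Im w$. This term is Lipschitz, is $O(|\zeta|^\nu)$, and is supported where $\zeta_2\le|\zeta_1|^\nu$. So we may assume that $w$ is real on the axis, and extend it by $w(\bar\zeta)=\overline{w(\zeta)}$. Let $h_r$ be its Cauchy integral over $\partial B_r$, which has real Taylor coefficients. The Cauchy--Pompeiu formula gives, in $B_r$,
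\[
|w-h_r|\le C\int_{-r}^r\min\Bigl\{1,\frac{r^\nu}{|\lambda|}\Bigr\}\log\frac{4r}{|\zeta_2-\lambda|}\,d\lambda\le Cr^\nu\log^2\frac1r\le Cr^{\mu'}.
\]
Hence $|h_r-h_{r/2}|\le Cr^{\mu'}$ in $B_{r/2}$. By Cauchy's estimates, the coefficients of order $j<\mu'$ converge along dyadic $r$ with error $Cr^{\mu'-j}$. Summing over the larger dyadic radii shows that the higher terms of $h_r$ are $O(r^{\mu'})$ in $B_{r/4}$.
\end{proof}

\begin{proposition}\label{expansion}
Suppose \eqref{flat} holds in chord coordinates. Then there is $c_1\in[0,1)$ such that
\begin{equation}\label{firstorder}
x(z)=\bigl(c_1z_1,(1-c_1)z_2\bigr)+O(|z|^{1+\alpha/2})\qquad\text{on }\overline\UU.
\end{equation}
The remainder is controlled by the data and by the constants and range of \eqref{flat} with $K=3$. If $c_1=0$, then either $\xi(s)=c_ks^ke_1+o(|s|^k)$ for some $k\ge2$ and $c_k\ne0$, or $\xi(s)=O(|s|^K)$ for every $K$.
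\end{proposition}

\begin{proof}
\emph{Step 1. A comparison solution.} Fix $K\ge3$. The Cauchy problem for \eqref{minty} with zero data on $\{F(z)=0\}$ is noncharacteristic. So there is a smooth function
\[
\Phi^0=\sum_{j=2}^{K+1}b_j(z_1)F(z)^j,\qquad b_2=\frac1{2(1+\varrho'^2)},
\]
which solves \eqref{minty} up to a smooth error $O(|F|^K)$. Put
\[
\Psi=\Phi-\Phi^0,\qquad w=\Psi_1-i\Psi_2,\qquad\zeta=z_1+iF(z).
\]
The function $w$ is Lipschitz near $0$, and $w(0)=0$. Subtracting the two equations, we find that in $\UU$
\begin{equation}\label{difference}
\bigl(\delta^{ij}+O(|z|)\bigr)\Psi_{ij}+b^i\Psi_i=O(|z|^K).
\end{equation}
The coefficients are bounded, and by \eqref{interior} their gradients are at most $C/\dist(z,\partial\UU)$.

\emph{Step 2. Improvement of decay.} Suppose $|w|\le C|z|^\mu$ on $\overline\UU$, where $1\le\mu\le K-2$. Let $\nu=\mu+\alpha$. At $z=\omega(s)$ we have $|s|,|\xi|\le|z|$ and
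\[
F(z)=\xi_2+O(|z||\xi|),\qquad w=\xi_1-i\xi_2+O(|F(z)|).
\]
Together with \eqref{flat}, this first gives $|\xi|\le C|z|^\mu$, and then
\begin{equation}\label{boundaryvalues}
|\zeta_2|+|\xi_2|+|w-\xi_1|\le C|z|^\nu\qquad\text{on }\partial\UU.
\end{equation}
So $\partial\UU$ lies in a cusp $\{|\zeta_2|\le C|\zeta|^\nu\}$. By \eqref{sides}, the region above the cusp is in $\UU$ and the region below is not. Each point of the cusp is therefore within $C|\zeta|^\nu$ of $\partial\UU$, and $|\Im w|\le C|\zeta|^\nu$ throughout the cusp.

The interior Schauder estimate for \eqref{difference} gives $|\nabla w|\le C|z|^\mu/\dist(z,\partial\UU)$. Since $2\partial_{\bar z}w=\Delta\Psi$ and $\partial_{\bar\zeta}w=\partial_{\bar z}w+O(|z||\nabla w|)$, we obtain
\[
|\partial_{\bar\zeta}w|\le C\min\{1,|\zeta|^\nu/\zeta_2\}\qquad(\zeta_2>0).
\]
Lemma~\ref{reflection} and the Lipschitz bound now show that $w=P(\zeta)+O(|z|^{\mu'})$ on $\overline\UU$, for any noninteger $\mu'\in[\mu+\alpha/2,\nu)$.

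With $\mu=1$ we get $w=c_1\zeta+O(|z|^{1+\alpha/2})$. Since $D\Phi^0=(0,z_2)+O(|z|^2)$, this is \eqref{firstorder}. The inequality $x\cdot y\ge0$ gives $0\le c_1\le1$. If $c_1=0$, we repeat the step as long as $P=0$. If a nonzero $P$ appears, its lowest term $c_k\zeta^k$ has $k\ge2$, and \eqref{boundaryvalues} gives $\xi(s)=c_ks^ke_1+o(|s|^k)$. Otherwise $\xi(s)=O(|s|^{K-2})$. As $K$ is arbitrary, the alternative follows.

\emph{Step 3. The bound $c_1<1$.} Since $y_-\in\partial u(0)$ and $u$ is strictly convex, the function
\[
\psi(z)=u(x(z))-u(0)+Lx_2(z)
\]
is positive in $\UU$. Let $B=D^2\Phi$. Then $\nabla\psi=B(y-y_-)$, so $|\nabla\psi|\ge c\det B$ near $0$. The matrix of $\mathcal A$ is $a=\cof(I-B)+(f/g)\cof B$, hence $\tr(aB(I-B))=2(f/g)\det B$. With \eqref{linearized}, this gives
\[
|\mathcal A\psi|=\bigl|\tr(aB(I-B))+(y-y_-)\cdot\mathcal Ax\bigr|\le C\det B\le C|\nabla\psi|.
\]
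For large $C$ and small $r$, the closure of $V=\{C|z|^{1+\alpha}<z_2,\ |z|<r\}$ lies in $\UU\cup\{0\}$. Consider $\varphi=z_2+Az_2^{1+\alpha/2}-|z|^{1+\alpha/2}$, with $A$ large and then $r$ small. It is nonpositive on the lateral boundary of $V$, and $\mathcal A\varphi\ge|z|^{\alpha/2-1}>C|\nabla\varphi|$ in $V$. The maximum principle yields $\psi\ge c\varphi$. On the other hand, $0\le u(x)-u(0)\le x\cdot y\le|z|^2$, so $\psi(\lambda e_2)=L(1-c_1)\lambda+o(\lambda)$. Therefore $c_1<1$.
\end{proof}

\section{The two-dimensional theorem}\label{planar}

\subsection{Removing the branches}

\begin{lemma}\label{nobranches}
If $c_1>0$ in Proposition~\ref{expansion}, then $\MM$ contains a neighborhood of $0$ in which
\begin{equation}\label{inverseholder}
|\xi(s)-\xi(s')|\ge c|s-s'|^2.
\end{equation}
\end{lemma}

\begin{proof}
For each gap $(a,b)$ of $\MM$, replace the arc $\omega([a,b])$ by the segment $[\omega(a),\omega(b)]$, which we call a \emph{bridge}. On a bridge, $x$ is constant and $y$ runs along $[\beta(a),\beta(b)]$. Let $\Lambda$ be the resulting curve. Along it, both $x$ and $y$ move to the right on Lipschitz graphs with small constant. So $\Lambda$ is a Lipschitz graph with constant at most $1/100$ near $0$, and $G=0$ on it. Let $\widetilde\UU$ be the region above $\Lambda$. These facts persist, with uniform constants, after recentering at $\beta(s_1)$ for small $s_1\in\MM$.

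At such a base point, consider the property
\[
(P_r)\qquad G(re_2/2)\ge Mr^2,\quad\text{and every bridge meeting }B_{2r}\text{ has length at most }r.
\]
We show that $(P_r)$ implies $(P_{\vartheta r})$ for small $r$, with suitable fixed $\vartheta$ and $M$.

\emph{Step 1. Growth of $G$.} Let $z\in\widetilde\UU\cap B_r$ with $y(z)\notin\overline{\Omega^*}$. Then $y(z)$ lies between the graph and the chord of a gap $(a,b)$. Let $z'$ be the point of the bridge corresponding to the point of this chord below $y(z)$. By \eqref{capcone}, $z-z'$ lies in a narrow vertical cone, so $|z'|<2r$. Thus $(P_r)$ gives $|a|,|b|\le3r$. An edge of a face through $y(z)$ cannot cross the chord, so it meets $\beta([a,b])$ in both directions. Hence $k(z)\le Cr$, and
\begin{equation}\label{smallcr}
|\bar\partial(x_1+iG)|\le Cr\qquad\text{in }\widetilde\UU\cap B_r.
\end{equation}
In particular $G$ is within $Cr^2$ of a positive harmonic function there. For $z'\in\Lambda\cap B_{r/4}$, the upward sector with vertex $z'$, radius $r/2$ and opening $2\pi/3$ lies in this region. Harnack's inequality and the harmonic barrier of degree $3/2$ in the sector give
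\begin{equation}\label{growth}
G\ge\bigl(cM(\lambda/r)^{3/2}-C\bigr)r^2\quad\text{on }B_{\lambda/8}(z'+\lambda e_2/2)\qquad(0<\lambda\le r/4).
\end{equation}

\emph{Step 2. Growth of $x_1$ along $\Lambda$.} Let $\varphi_0$ be a smooth function, radial about $-e_2/8$, which vanishes for radii at least $13/16$ and has $\Delta\varphi_0>0$ for radii in $[1/16,13/16)$. Put $\varphi=\varphi_0((z-z')/\lambda)$. Then $\Delta\varphi\ge0$ in $\widetilde\UU$, and $\Delta\varphi\ge c\lambda^{-2}$ on the disc in \eqref{growth}. By \eqref{smallcr} and Stokes' formula,
\[
\int_{\widetilde\UU}G\Delta\varphi=-\int_{\widetilde\UU}\nabla G\cdot\nabla\varphi\le\Bigl|\int_\Lambda x_1\,d\varphi\Bigr|+Cr^2.
\]
It follows that
\begin{equation}\label{flux}
\osc_{\Lambda\cap B_\lambda(z')}x_1\ge\bigl(cM(\lambda/r)^{3/2}-C\bigr)r^2.
\end{equation}

\emph{Step 3. Iteration.} Choose $\vartheta\le1/16$ with $c\vartheta^{3/2}\ge2\vartheta^2$, and then $M$ large. The first half of $(P_{\vartheta r})$ follows from \eqref{growth}. For $\lambda=\vartheta r/2$ the right side of \eqref{flux} is at least $r^2$. A bridge of length greater than $\vartheta r$ meeting $B_{2\vartheta r}$ would contain one of the sets $\Lambda\cap B_\lambda(z')$. This is impossible, since $x_1$ is constant on it. So $(P_{\vartheta r})$ holds.

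At the origin, \eqref{firstorder} gives $G(re_2/2)=c_1r/2+o(r)$. Applied at both ends of a bridge, it also shows that the bridges meeting $B_{3r}$ have length $o(r)$. Fix a small $r$. By continuity, $(P_r)$ holds at all base points $s_1\in\MM$ near $0$, and hence so does $(P_{\vartheta^jr})$ for every $j$. No such point can be the endpoint of a gap, so $\MM$ contains a neighborhood of $0$. Finally, apply \eqref{flux} at a base point midway between $\omega(s)$ and $\omega(s')$, at a scale comparable to their distance. Since $\xi$ moves monotonically along $\Sigma_0$, we get \eqref{inverseholder}.
\end{proof}

\subsection{Smoothness}

\begin{proposition}\label{smooth}
Suppose that the face of $x_0$ is a transversal chord, and that at both endpoints \eqref{flat} holds and $c_1>0$. Then $x_0$ is an interface point.
\end{proposition}

\begin{proof}
By Lemma~\ref{nobranches} at both endpoints, $\Sigma=\Sigma_0$ near $x_0$. The faces of its points are transversal chords, whose endpoints are $C^{1/2}$ functions of the point. So \eqref{normal} gives \eqref{flat} with $\alpha=1/2$ at all these points, with uniform constants.

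By \eqref{firstorder}, at distance $d$ from any nearby boundary point the pairs $(x,y)$ corresponding to $\overline\UU$ lie within $Cd^{5/4}$ of a two-dimensional plane. On this plane, increments satisfy $\Delta x\cdot\Delta y\ge0$. Our changes of coordinates preserve this inequality. So the plane is a graph of bounded slope over $z=x+y$ also in the chord coordinates at $y_+$, which we now fix. Interpolation with \eqref{interior} for $k=3$ gives
\[
|D^2x(z)|\le C\dist(z,\partial\UU)^{\delta-1},\qquad\delta=1/12.
\]
Since $\partial\UU=\Lambda$ is Lipschitz, $x\in C^{1,\delta}(\overline\UU)$ near $0$. As $0<c_1<1$, both $Dx(0)$ and $Dy(0)$ are invertible. Thus $u$ is $C^{2,\delta}$ with $D^2u>0$ up to $\Sigma$ from above. The same holds from below.

Suppose $u$ is $C^{k,\delta}$ up to $\Sigma$ on both sides, with $k\ge2$. The jump of $Du$ is normal to $\Sigma$, so $\Sigma$ is $C^{k,\delta}$. On the upper side, $G=F(Du)$ vanishes on $\Sigma$ and satisfies
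\[
u^{ij}G_{ij}=F_{ij}(Du)u_{ij}+F_i(Du)\,\partial_i\log\frac f{g(Du)}\in C^{k-2,\delta}.
\]
Boundary Schauder theory gives $G\in C^{k,\delta}$. So the vector $D^2u\,DF(Du)=\nabla G$ and the determinant $\det D^2u$ are $C^{k-1,\delta}$. Together with $DF(Du)$, they determine the positive $2\times2$ matrix $D^2u$ smoothly. Hence $u\in C^{k+1,\delta}$ on this side, and likewise on the other. Induction completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Parametrize a smooth arc of $O\cap\partial\Omega^*$ by arclength $\sigma$, and let $\xi(\sigma)$ be the value of $Dv$. Let $Y_k$, $k\ge2$, be the set of $\sigma_0$ such that
\[
\xi(\sigma)-\xi(\sigma_0)=p(\sigma-\sigma_0)^k+o(|\sigma-\sigma_0|^k)\quad\text{for some }p\ne0.
\]
Let $Y_\infty$ be the set where this increment vanishes to infinite order.

Each $Y_k$ is countable. Indeed, it is the union over $j$ of the subsets on which $|\xi(\sigma)-\xi(\sigma_0)|\le j|\sigma-\sigma_0|^k$ for $|\sigma-\sigma_0|\le1/j$. Suppose distinct points $\sigma_i$ of one subset converge to a point $\sigma_0$ of it. Comparing $\xi$ at $\sigma_i$ and at $\sigma_i+\epsilon(\sigma_i-\sigma_0)$, we get
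\[
|p|\bigl((1+\epsilon)^k-1\bigr)\le j\epsilon^k,
\]
which fails for small $\epsilon$. So each subset is discrete. For every $K$, the set $Y_\infty$ is a countable union of sets on which $\xi$ is H\"older continuous with exponent $K$. Hence $\dimH\xi(Y_\infty)=0$.

Countably many arcs cover the smooth part of $O\cap\partial\Omega^*$. Let $\mathcal Z$ be the union of the images of all their sets $Y_k$ and $Y_\infty$. Then $\dimH\mathcal Z=0$. Lemmas~\ref{smallcaps} and~\ref{flatness} and Propositions~\ref{expansion} and~\ref{smooth} show that
\[
\Se\subset\mathcal C\cup\mathcal N\cup\mathcal N_\alpha\cup\mathcal Z\qquad(0<\alpha<1).
\]
Thus $\HH^\alpha(\Se)=0$ for every $\alpha>0$.
\end{proof}

The following construction uses the holomorphic representation of area-preserving gradient maps, which is developed in \cite{RS}.

\begin{example}\label{cantor}
Let $Z\subset[0,1]$ be a Cantor set. Choose $\phi\ge0$ with zero set $Z$, such that $\phi-1\in C_c^\infty(\R)$ has integral zero. Let $W(s+it)$ be holomorphic in $\{t>0\}$, with
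\[
W'(\zeta)=1+\frac i\pi\int_\R\frac{\phi(\lambda)-1}{\zeta-\lambda}\,d\lambda.
\]
Then $W$ is smooth up to the real axis, $W-\zeta$ is bounded, and $\Re W'>0$ is the Poisson extension of $\phi$. Adding a constant, we arrange that $\varrho=\Im W\ge1$ on the axis.

Set $x=(\Re W,t)$ and $y=(s,\Im W)$. The first map is a homeomorphism of the closed upper half plane. By the Cauchy--Riemann equations, $y=Du(x)$ for a convex $u$ with $\det D^2u=1$ and $u_{11}=1/\Re W'$. Its even extension in $x_2$ is convex, because $\varrho>0$.

Take a bounded smooth domain in $\{y_2>\varrho(y_1)\}$ whose boundary contains the graph over $[-1,2]$. Let $\Omega^*$ be its union with its mirror image. Let $g$ and $f$ be the uniform densities on $\Omega^*$ and $(Du)^{-1}(\Omega^*)$, and let $\Omega$ be a thin neighborhood of $\Re W([0,1])\times\{0\}$. Then $\Sigma=\Omega\cap\{x_2=0\}$, and $u_{11}$ is unbounded near every point of the Cantor set $\Re W(Z)\times\{0\}$. This set is contained in $\Se$.
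\end{example}

\section{Higher dimensions}\label{higher}

\begin{proof}[Proof of Corollary~\ref{revolution}]
The optimal map is unique, so averaging $u$ over the symmetry group does not change $Du$ in $\Omega$. We may therefore write $u(x',x_n)=\bar u(|x'|,x_n)$, where $\bar u$ is convex on $\R^2$ and even in its first variable. Up to a common constant, $D\bar u$ transports $x_1^{n-2}f$ to $y_1^{n-2}g$ on the meridian half planes.

Let $x_0\in\Omega$ lie off the axis. The corresponding face of $\bar u$ is contained in $\{y_1>0\}$. Otherwise $u$ would be constant on the $(n-1)$-dimensional disc bounded by the orbit of $x_0$. Thickening a piece of this disc near $x_0$, we would obtain convex subsets of $\Omega$ of volume $ch$ on which $\osc u\le Ch$. For small $h$ this contradicts \eqref{volume}, since $n\ge3$.

Choose $\delta>0$ such that the face lies in $\{y_1>\delta\}$ and the line $\{y_1=\delta\}$ is transversal to the boundary of the meridian target. Restrict the planar target to $\{y_1>\delta\}$, restrict the source to its preimage, and normalize the masses. The potential is still $\bar u$, and Theorem~\ref{main} applies in a neighborhood of the point corresponding to $x_0$. There, rotation carries regular points to regular points and interface points to interface points. Off the axis, $\Se$ is thus locally contained in the rotation of a set of dimension zero. Such a set has dimension at most $n-2$, and so does the axis.
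\end{proof}

\end{document}
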